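\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathsf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ba}{\bar a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\begin{document}

\title{Sharp critical behavior of gradient fields\\ at the depinning transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a massless gradient field on $\Z^d$, $d\ge2$, under a $\delta$-pinning of small strength $\e$. For every even nearest-neighbor potential whose second derivative is bounded above and away from zero, we find the decay rate of the two-point function, and in $d=2$ the variance, up to a factor $1+o(1)$. For Gaussian interactions, possibly of infinite range, we show that the two-point function lies between two massive Green functions with asymptotically equal masses. This proves the asymptotics expected by Bolthausen and Velenik and, for nearest-neighbor interactions, answers their question about universality.
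\end{abstract}

\section{Introduction}

An interface with continuous heights can be translated vertically at no cost, and its correlations therefore decay slowly. Any reward for touching height zero removes this invariance and produces a finite correlation length. We determine how this length diverges as the reward vanishes.

For $d\ge2$ and $\Lambda\Subset\Z^d$, the model is
\begin{equation}\label{model}
\mu^\e_\Lambda(d\phi)=\frac1{Z^\e_\Lambda}e^{-H(\phi)}\prod_{x\in\Lambda}\bigl(d\phi_x+\e\delta_0(d\phi_x)\bigr)\prod_{x\notin\Lambda}\delta_0(d\phi_x).
\end{equation}
The inverse temperature is absorbed in $H$, which is of one of two types.
\begin{itemize}
\item[(C)] $H=\sum_x\sum_{i=1}^dV(\nabla_i\phi(x))$, where $\nabla_i\phi(x)=\phi_{x+e_i}-\phi_x$, and $V$ is even and $C^2$ with $0<c_-\le V''\le c_+<\infty$.
\item[(G)] $H=\frac14\sum_{x,y}p(x-y)(\phi_x-\phi_y)^2$, where $p$ is a symmetric irreducible probability on $\Z^d$ with a finite moment of some order larger than $2$. Its covariance matrix is denoted by $\cQ$.
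\end{itemize}

Localization for all $\e>0$ in $d=2$ goes back to \cite{DMRR,BB,DV}, and exponential decay of correlations for convex interactions to \cite{IV}. The critical behavior was studied by Bolthausen and Velenik \cite{BV}. In case (G), with an exponential moment, they proved that the decay rate, or \emph{mass}, is within constant factors of $\e^{1/2}|\log\e|^{-3/4}$ for $d=2$ and of $\e^{1/2}$ for $d\ge3$. They also obtained the two-dimensional variance with an error $O(\log|\log\e|)$. They left open the exact asymptotics of the mass and the extension to non-quadratic $V$; see also the survey \cite{Ve}. We know of no later improvement for this model. Related bounds for the membrane model are in \cite{BCK,Sch}, and sharp asymptotics for random walks in a small i.i.d.\ potential, $d\ge3$, are in \cite{MM}.

The measure \eqref{model} is a mixture of fields vanishing on a random set. This set has a small density $\rho$, each of its points has a capacity $\kappa$, and the field has an effective stiffness $\ba$. We prove that the squared mass is asymptotic to $\rho\kappa/\ba$. This is the ``strange term'' of perforated domains \cite{CM}, an analogy used as a heuristic for pinning in \cite{Sch}. A scaling limit would not suffice, since the distance is sent to infinity before $\e\to0$. Atypical regions, both of the pinned set and of the field, must be controlled on an exponential scale.

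In case (C) we work with the Dirichlet form of the Helffer--Sj\"ostrand representation \cite{NS,DGI,GOS}. Correlations are bounded below by an energy estimate for the logarithm of the Green function, in the manner of Moser. They are bounded above by an Agmon estimate \cite{Ag} whose weight contains the homogenization corrector. Weighted energy methods, without sharp constants, were used for pinning in \cite{BCK,Sch}. Case (G) is simpler, because the two-point function satisfies an exact equation.

Section \ref{results} states the results. Section \ref{geometry} describes the pinned set. Sections \ref{variance} and \ref{mass} treat the variance and the mass in case (C), and Section \ref{gauss} treats case (G). The tools from the theory of gradient fields are collected in two appendices.

\section{Results}\label{results}

We write $|x|$ for the Euclidean norm. The distance $\dist$ and the balls $B(x,r)$ refer to the supremum norm, $kQ$ is the concentric dilation of a cube $Q$, and $(v)_S$ is the average of $v$ over $S$. Lengths are tacitly rounded to integers. Constants $c,C$ depend only on the interaction and $d$, unless a subscript indicates otherwise.

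Expanding the product in \eqref{model} gives
\[
\mu_\Lambda^\e=\sum_{A\supset\Lambda^c}\nu(A)\,\mu_A,\qquad \nu(A)\propto\e^{|A\cap\Lambda|}Z_A .
\]
Here $\mu_A$ is the Gibbs measure of $H$ with $\phi=0$ on $A$, and $Z_A$ is its partition function. Note that we include $\Lambda^c$ in the pinned set $A$.

Assume (C). As $\dist(0,A)\to\infty$, the gradients under $\mu_A$ converge to the zero-tilt state $\mu$ of \cite{FS}. If $d\ge3$, the heights converge too, and $\phi_0$ has a limiting $C^2$ density $f$ with $f''(0)<0$ (Lemma \ref{loc} and \eqref{crude}). Let $\mathcal S$ be the smooth local functions of the gradients which are bounded with bounded derivatives. Put $\tau_x\phi=\phi(\cdot+x)$, $D_iF=F\circ\tau_{e_i}-F$ and $\partial_y=\partial/\partial\phi_y$. The effective stiffness $\ba\in[c_-,c_+]$ is defined by
\begin{equation}\label{abar}
\ba|\theta|^2=\inf_{F\in\mathcal S}\mu\Bigl[\sum_iV''(\nabla_i\phi(0))(\theta_i+D_iF)^2+\sum_y(\partial_yF)^2\Bigr],\qquad\theta\in\mathbb R^d.
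\end{equation}
The right side is a quadratic form with the symmetries of the lattice, hence a multiple of $|\theta|^2$. This is the coefficient of \cite{NS,GOS}; for H\"older continuous $V''$ it is the Hessian of the surface tension \cite{AW}.

\begin{theorem}\label{T1}
Assume (C), and set
\[
m=\begin{cases}(32\pi^2\ba)^{1/4}\,\e^{1/2}|\log\e|^{-3/4},&d=2,\\[2pt] (-f''(0)/\ba)^{1/2}\,\e^{1/2},&d\ge3.\end{cases}
\]
For every $\delta>0$ and all sufficiently small $\e>0$, there is $N_0$ such that
\[
e^{-(1+\delta)m|x|}\le\mu^\e_\Lambda(\phi_0\phi_x)\le e^{-(1-\delta)m|x|}
\]
whenever $|x|\ge N_0$ and $\Lambda\supset B(0,2|x|)$.
\end{theorem}

\begin{theorem}\label{T2}
Assume (C) and $d=2$. As $\e\to0$, uniformly in $\Lambda\supset B(0,1/\e)$,
\[
\mu^\e_\Lambda(\phi_0^2)=(1+o(1))\frac{|\log\e|}{4\pi\ba}.
\]
\end{theorem}

In case (G), the limit $C^\e(x)=\lim_{\Lambda\nearrow\Z^d}\mu_\Lambda^\e(\phi_0\phi_x)$ exists by the monotonicity of $\nu$ in $\Lambda$ \cite{BV}. Let $P$ be the transition operator of $p$, and $G^s=(I-P+s)^{-1}(0,\cdot)$.

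\begin{theorem}\label{T3}
Assume (G). Let $\sigma^2=|\log\e|/(2\pi\sqrt{\det\cQ})$ if $d=2$, and $\sigma^2=G^0(0)$ if $d\ge3$. Put $\lambda=\e/(\sqrt{2\pi}\,\sigma^3)$. There is $\vartheta=\vartheta(\e)\to0$, of order at most $\log|\log\e|/|\log\e|$ if $d=2$, such that
\begin{equation}\label{sandwich}
G^{(1+\vartheta)\lambda}(x)\le C^\e(x)\le G^{(1-\vartheta)\lambda}(x)\qquad\text{for all }x\in\Z^d.
\end{equation}
In particular:

a) If $p$ has an exponential moment, then, uniformly in $|x|=1$,
\[
-\lim_{k\to\infty}\tfrac1k\log C^\e([kx])=(1+o(1))\sqrt{2\lambda\;x\cdot\cQ^{-1}x}.
\]

b) If $d=2$, there is a constant $K_p$ such that
\[
C^\e(0)=\frac{|\log\e|+\frac32\log|\log\e|}{2\pi\sqrt{\det\cQ}}+K_p+o(1).
\]
\end{theorem}

\begin{remark}
1. The limit in a) exists by \cite[Appendix A]{BV}. For $d=2$, part a) is the formula anticipated after the main theorem on the mass in \cite{BV}, with $\varphi(x)=2\sqrt\pi(\det\cQ)^{3/8}(x\cdot\cQ^{-1}x)^{1/2}$.

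2. In case (C), the mass is asymptotically isotropic. In $d=2$ it depends on $V$ only through $\ba$. In $d\ge3$ it also depends on the one-site density $f$.
\end{remark}

We next describe the pinned set in case (C). Set
\[
\kappa=\frac{4\pi\ba}{|\log\e|},\quad\rho=\e\sqrt{\frac\kappa{2\pi}}\quad(d=2);\qquad \kappa=-\frac{f''(0)}{f(0)},\quad\rho=\e f(0)\quad(d\ge3).
\]
Then $\lambda:=\rho\kappa=\ba m^2$. We use the lengths
\[
\xi=1/m,\qquad\ell=\rho^{-1/d},\qquad r_0=\ell(\log\ell)^{-1/3},\qquad L=\ell(\log\ell)^{1/10}.
\]
For $d=2$ we have $\e\ell^2\asymp\sqrt{\log\ell}$ and $\xi\asymp\ell\sqrt{\log\ell}$. For $d\ge3$ we have $\e\ell^d\asymp1$ and $\xi\asymp\ell^{d/2}$. In both cases,
\begin{equation}\label{scales}
\e r_0^d\to0,\qquad\rho L^d\to\infty,\qquad\kappa r_0^{-d}L^2\to0,\qquad L/\xi\to0 .
\end{equation}
A point $z$ is \emph{$r$-isolated in} a cube $Q$ if $B(z,2r)\subset Q$ and $A\cap B(z,2r)=\{z\}$. Let $Y_r(Q)$ be the number of such points. Let $U(Q)$ be the union of $Q$ and the half-space $\{y:y_1>\max_{x\in Q}x_1\}$. We write $\nu^Q$ for $\nu$ conditioned on an arbitrary configuration outside $U(Q)$.

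\begin{theorem}\label{T4}
Assume (C). The following hold for small $\e$, uniformly in $\Lambda$, $Q$ and the conditioning.

1. For $y\in U(Q)$ and $R\ge2$, $\ \nu^Q(\dist(y,A)>R)\le C\exp(-c\e R^d/\sqrt{\log R})$.

2. The measure $\nu$ dominates the Bernoulli measure on $\Lambda$ of density $c\rho$.

3. If $Q\subset\Lambda$ has side $L$, then $Y_{r_0}(Q)/(\rho L^d)\to1$ in $\nu^Q$-probability as $\e\to0$.
\end{theorem}

For $d=2$, the domination in part 2 was also left open in \cite{BV}.

We do not treat non-quadratic interactions beyond nearest neighbors, nor the square-well potential. In case (C) we also do not prove that the thermodynamic limit or the limit defining the mass exists. Theorem \ref{T1} applies to all their limit points.

\section{Geometry of the pinned sites: Proof of Theorem \ref{T4}}\label{geometry}

We assume (C) until Section \ref{gauss}. We fix a small $\delta>0$ and write $\delta'$ for quantities, independent of $\e$, that tend to $0$ with $\delta$. All estimates are for $\e\le\e_0(\delta)$, and $o(1)$ refers to $\e\to0$ at fixed $\delta$.

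Let $\mu_A^\eta$ be the Gibbs measure with values $\eta$ on $A$. We write $\E$ for the expectation under the measure at hand. For functions $v(x,\phi)$ with $v(x,\cdot)\in H^1(\mu_A^\eta)$, put $\partial=(\partial_y)_{y\notin A}$ and
\[
\Gamma(v)(x)=\sum_iV''(\nabla_i\phi(x))(\nabla_iv(x))^2+|\partial v(x)|^2,\qquad\cE_S(v)=\sum_{x\in S}\E\,\Gamma(v)(x).
\]
Let $\cE=\cE_{\Z^d}$, with bilinear form $\cE(\cdot,\cdot)$. Let $G_A$ be the Green function of $\nabla^*\nabla$ with zero values on $A$. Finally, $\Lip$ is the Lipschitz constant for the supremum norm, and $\alpha\in(0,1)$ is the exponent in \eqref{nash}.

\subsection{One pinned site}

For $z\notin A$, let $e^{-W}$ be the density of $\phi_z$ under $\mu_A^\eta$. When $\eta=0$ it is even, and we call it $f_{A,z}$. Differentiating twice,
\begin{equation}\label{cap}
W''(t)=\E\,\partial_z^2H-\Var(\partial_zH)=\inf\{\cE(v):v(z)=1,\ v=0\text{ on }A\},
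\end{equation}
where both expressions are computed under $\mu_A^\eta(\,\cdot\mid\phi_z=t)$. For the second equality, write $v=1_z+v'$ and minimize over $v'$ using \eqref{HS}. Jensen's inequality and deterministic test functions give
\begin{equation}\label{crude}
c_-/G_A(z,z)\le W''\le c_+/G_A(z,z).
\end{equation}
Consequently,
\begin{equation}\label{insert}
\nu(A\cup\{z\})/\nu(A)=\e f_{A,z}(0)\asymp\e\,G_A(z,z)^{-1/2}.
\end{equation}
In particular, the conditional probability that a site of $\Lambda$ is pinned, given all other sites, is at most $C\e$. We recall that $G_A(z,z)\le C\log(2+\dist(z,A))$, and that $G_A(z,z)\le C$ if $d\ge3$.

Call $z$ \emph{anchored} if $d\ge3$, or if $d=2$ and $G_A(z,z)\le(1+\delta)(2\pi)^{-1}\log\ell$. Put $b=\alpha\delta/4$.

\begin{proposition}\label{one}
Let $\ell^{1-\delta}\le r\le\ell$, $B=B(z,r)$ and $A\cap B=\emptyset$.

1. We have $\e f_{A,z}(0)\le(1+\delta')\rho$. Under $\mu_{A\cup\{z\}}$ there is a $[0,1]$-valued function $v_z$, supported in $B(z,r/2)$, with $v_z(z)=1$ and $\cE(v_z)\le(1+\delta')\kappa$.

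2. If $z$ is anchored, then $\e f_{A,z}(0)\ge(1-\delta')\rho$. If moreover $d=2$, then $|\kappa\mu_A(\phi_z^2)-1|\le\delta'$.

3. Let $c_B(\eta)$ be $W''(0)$ for the measure $\mu^\eta_{B^c}$. There is a function $\tilde c$ of the heights on the outer boundary of $B$ such that
\[
0\le\tilde c\le\min(c_B,C\kappa),\qquad\mu_{A\cup\{z\}}(\tilde c)\ge(1-\delta')\kappa,\qquad\Lip\tilde c\le C_\delta\kappa\,\xi\,\ell^{-1-b}.
\]
\end{proposition}

For $d=2$, a local limit theorem in a box, with a rate and for Lipschitz $V''$, was proved by Wu \cite{Wu}. Our argument is different and allows general sets $A$.

\begin{proof}
\emph{The case $d=2$.} We estimate \eqref{cap} for $\|\eta\|_\infty,|t|\le\ell^b$. Take a smooth $\chi$ equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[1-\delta,\infty)$, with $\int\chi'^2\le1+\delta'$. Set $\psi(y)=\chi(\log|y-z|/\log r)$. Then
\[
\|\nabla\psi\|_2^2\le(1+\delta')2\pi/\log r,\qquad\|\nabla^2\psi\|_2^2\le C_\delta r^{-2\delta}.
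\]
The support of $\nabla\psi$ is at distance at least $r^\delta/2$ from $A\cup\{z\}$, so Lemmas \ref{loc} and \ref{dual} apply there. The function $\Psi$ of Lemma \ref{primal} is admissible in \eqref{cap}, and $\cE(\Psi)\le(1+\delta')\kappa$. Truncating it to $[0,1]$ gives $v_z$. We also get $W''(t)\le(1+\delta')\kappa$.

Now let $z$ be anchored, and put $\psi^*=(2\pi)^{-1}(\log r)\psi$. Then
\[
\|\nabla(G_A(z,\cdot)-\psi^*)\|_2^2=G_A(z,z)-2\psi^*(z)+\|\nabla\psi^*\|_2^2\le\delta'\log r .
\]
For any admissible $v$ it follows that
\[
1=\sum\nabla G_A(z,\cdot)\cdot\E\nabla v\le\sum\nabla\psi^*\cdot\E\nabla v+(\delta'\cE(v)\log r)^{1/2}.
\]
Replace $\nabla\psi^*$ by its averages on cubes of side $n(\delta)$, which changes it by $o(1)$ in $\ell^2$, and apply Lemma \ref{dual} in each cube. The right side is then at most $(1+\delta')(\cE(v)/\kappa)^{1/2}$. Hence $W''(t)\ge(1-\delta')\kappa$.

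For $\eta=0$, we integrate these bounds twice. For $|t|>\ell^b$ we use \eqref{crude}, which gives $W''\ge c\kappa$ in the anchored case. This proves parts 1 and 2.

For part 3, note that $z$ is anchored for the set $B^c$. So we may take
\[
\tilde c=(1-\delta')\kappa\bigl(1-\ell^{-b}\max\nolimits_{\partial B}|\phi|\bigr)_+ .
\]
By the Brascamp--Lieb bound, the maximum has mean at most $C\log\ell$ under $\mu_{A\cup\{z\}}$.

\emph{The case $d\ge3$.} Lemma \ref{loc} gives $\e f_{A,z}(0)=(1+o(1))\rho$ and, for $\eta=0$, $W''(0)=\kappa+o(1)$. To obtain $v_z$, multiply the minimizer in \eqref{cap} by a cutoff with gradient at most $C/((1+|y-z|)\log r)$, and truncate. By Hardy's inequality this increases the energy by at most $o(1)$.

For part 3, the first formula in \eqref{cap} reads
\[
c_B=\E\sum_{y\sim z}V''(\phi_y)-\Var\Bigl(\sum_{y\sim z}V'(\phi_y)\Bigr),
\]
conditionally on $\phi_z=0$ and on the field outside $B$. Conditioning decreases a variance on average, so $\mu_{A\cup\{z\}}(c_B)\ge\kappa-o(1)$. The conditional standard deviation is bounded, and it is $C$-Lipschitz in $\eta$ by the coupling of Appendix \ref{appA}. Replace $V''$ by a Lipschitz minorant which changes the mean by at most $\delta$; this is possible since $\E\phi_y^2\le C$. The positive part of the resulting function is $\tilde c$. It has $\Lip\tilde c\le C_\delta$, which is enough because $\xi\ge c\ell^{3/2}$.
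\end{proof}

\subsection{Proof of points 1 and 2}

We insert pinned sites as in \cite{DV,IV,BV}. The new observation is that the free half-space suffices for this.

Let $E_R=\{R<\dist(y,A)\le2R\}$. The set $U(Q)\cap B(y,R)$ has at least $cR^d$ points. For $A\in E_R$, adding any subset $S$ of it multiplies the weight by at least $(c\e/\sqrt{\log R})^{|S|}$, by \eqref{insert}. The map $(A,S)\mapsto A\cup S$ is injective, so
\[
\nu^Q(E_R)\le(1+c\e/\sqrt{\log R})^{-cR^d}.
\]
Summing over $R,2R,4R,\dots$ proves point 1.

For point 2, only $d=2$ needs an argument. By \eqref{insert} and point 1,
\[
\nu^{\{y\}}(y\in A)\ge c\rho\,\nu^{\{y\}}(0<\dist(y,A)\le\ell^2)\ge c\rho/2 .
\]
Revealing the sites in lexicographic order gives the domination.

\subsection{Proof of point 3}

Let $Q\subset\Lambda$ and $\ell^{1-\delta}\le r\le\ell$. Remove the points $z_1,\dots,z_k$ one at a time and use Proposition \ref{one}. Under any conditioning outside $Q$, this gives
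\begin{equation}\label{fact}
\nu(z_1,\dots,z_k\text{ are $r$-isolated in }Q\mid\cdot\,)\le((1+\delta')\rho)^k
\end{equation}
for distinct points.

Next we show that a given $z\in Q$ is anchored with $\nu^Q$-probability $1-o(1)$, when $Q$ has side at most $L$. Let $d=2$, $n=\lceil\log\ell\rceil$ and $l=\ell\log\ell$. Apply point 1 to $n$ points of the free half-space. With probability $1-o(1)$, the set $A$ contains points $z_1,\dots,z_n$ at mutual distances at least $l$, all within $Cnl$ of $z$.

The potential kernel satisfies $\mathfrak a(y)=\mathsf g\log|y|+O(1)$, with $\mathsf g=1/(2\pi)$. Since $v(z)=v(z)-\frac1n\sum v(z_i)$ when $v$ vanishes on $A$, the variational formula for $G_A(z,z)$ gives
\begin{equation}\label{anchor}
G_A(z,z)\le\frac2n\sum_i\mathfrak a(z-z_i)-\frac1{n^2}\sum_{i\ne j}\mathfrak a(z_i-z_j)\le\mathsf g\log\ell+C\log\log\ell .
\end{equation}

If $B(z,2r_0)\subset Q$, the probability that $z$ is $r_0$-isolated equals
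\[
\nu^Q\bigl[1_{\{A\cap B(z,2r_0)=\emptyset\}}\,\e f_{A,z}(0)\bigr].
\]
This is at least $(1-\delta')\rho$, by \eqref{anchor}, \eqref{scales} and Proposition \ref{one}. So $Y=Y_{r_0}(Q)$ has mean at least $(1-\delta')\rho L^d$. By \eqref{fact}, its second moment is at most $(1+\delta')(\rho L^d)^2$. As $\delta$ is arbitrary, point 3 follows. \qed

\section{Asymptotics of the variance}\label{variance}

With $\nu$-probability $1-o(1)$, the origin is anchored and $A\cap B(0,r_0)=\emptyset$. On this event, $|\kappa\mu_A(\phi_0^2)-1|\le\delta'$ by Proposition \ref{one}. In general $\mu_A(\phi_0^2)\le C\log(2+\dist(0,A))$, so $\kappa\mu_A(\phi_0^2)$ is bounded in $L^2(\nu)$ by point 1 of Theorem \ref{T4}. This proves Theorem \ref{T2}. \qed

\section{Asymptotics of the mass: Proof of Theorem \ref{T1}}\label{mass}

Let $N=|x|$. It is enough to prove the bounds with $\delta'$ in place of $\delta$, and with prefactors depending on $\e$ and $\delta$.

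If $0\in A$, then $\mu_A(\phi_0\phi_x)=0$. Otherwise, Appendix \ref{appA} provides a bounded function $g\ge0$, vanishing on $A$, such that
\begin{equation}\label{g}
\mu_A(\phi_0\phi_x)=\E g(x),\qquad\cE(g,v)=\E v(0)\quad\text{for all $v$ vanishing on $A$}.
\end{equation}
Moreover $g(0,\phi)\ge1/(2dc_+)$, as one sees from the first holding time of the walk.

\subsection{Proof of the upper bound on the mass}

Put $r=\ell^{1-\delta}$ and $D=\xi/\delta^2$.

\subsubsection*{Step 1: A sparse tube}

Partition $\Z^d$ into cubes of side $\xi$. Call such a cube $Q$ \emph{sparse} if
\begin{itemize}
\item $Y_r(Q)\le(1+\delta')\rho|Q|$, and $Q$ contains at most $\delta\rho|Q|$ other pinned sites;
\item no subcube of side $\ell^{1-\delta/2}$ contains more than $k=k(\delta)$ pinned sites.
\end{itemize}
For suitable $\delta'$ and $k$, a cube $Q\subset\Lambda$ is sparse with probability $1-o(1)$, whatever the configuration outside. Indeed, \eqref{fact} bounds the mean of $(1+\delta)^{Y_r(Q)}$ by $\exp(\delta(1+\delta')\rho|Q|)$. The mean number of other pinned sites is at most $C\e|Q|(\e r^d+r/\xi)=o(\rho|Q|)$. The last condition fails with probability at most $|Q|(\ell^{-\delta/2})^k$.

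Let $T$ be the union of the cubes within distance $3D$ of the segment $[0,x]$. Consider the event that all these cubes are sparse, and that those within distance $3D$ of $0$ or $x$ are empty. By successive conditioning, it has probability at least $c_{\e,\delta}e^{-o(1)N/\xi}$. So it suffices to bound $\E g(x)$ below for $A$ in this event.

The balls $B(z,r)$, $z\in A\cap T$, can be covered by cubes $O$ of side at most $C_\delta r$ with disjoint triples $3O$. We call them \emph{holes}. To construct them, start from the balls, and merge two cubes whenever their triples meet. A cube formed from $j$ balls has side at most $C^jr$. If $j\le2^{d+1}k$, this is less than $\ell^{1-\delta/2}$, so that in fact $j\le2^dk$. By induction, $j\le 2^dk$ throughout.

\subsubsection*{Step 2: The energy of $\log g$}

Let $u=g+\tau$ with $\tau>0$, and let $w=\log u$. Let $h$ be bounded and vanish on $A$. Then $\cE(u,h^2/u)\ge0$ by \eqref{g}. On an edge, with endpoint values $u,u'$ and $h,h'$, Picone's identity reads
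\begin{equation}\label{picone}
(h'-h)^2-(u'-u)\Bigl(\frac{h'^2}{u'}-\frac{h^2}u\Bigr)=uu'\Bigl(\frac hu-\frac{h'}{u'}\Bigr)^2 .
\end{equation}
The right side is nonnegative, and it is at least $(\log u-\log u')^2$ if $h=h'=1$. Similarly, $|\partial h|^2-\partial u\cdot\partial(h^2/u)=|\partial h-h\,\partial w|^2$. Hence $\cE_S(w)\le\cE(h)$ if $h\equiv1$ on $S$ and its neighbors.

Let $y$ be a lattice point within distance $1$ of $[0,x]$, and $K=B(y,D)$. Take a cutoff $\zeta$ equal to $1$ on $B(y,(1+\delta)D)$ and to $0$ off $B(y,(1+2\delta)D)$, with
\[
\cE(\zeta)\le CD^{d-2}/\delta\le\delta'\lambda|K| .
\]
Put $h=(\zeta-\max_zv_z)_+$, where $z$ runs over the pinned sites in the support of $\zeta$. For isolated $z$, the function $v_z$ comes from Proposition \ref{one}. For the others, take a deterministic function with the same properties, but with energy at most $C\kappa$. Since $\cE(\max v_z)\le\sum\cE(v_z)$, sparseness gives
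\begin{equation}\label{logenergy}
\cE_S(w)\le(1+\delta')\lambda|K|,\qquad S=B(y,D+3\xi)\setminus\bigcup O .
\end{equation}

\subsubsection*{Step 3: The slope of $\log g$}

We modify $\E w$ inside each $2O$. Using a cutoff, we interpolate between $\E w$ and its average on $3O\setminus O$, so that the new function $\bar w$ is constant on $O$ and its neighbors. Poincar\'e's inequality on the annulus gives $\sum_{3O}|\nabla\bar w|^2\le C\cE_{3O\setminus O}(w)$. Therefore
\begin{equation}\label{barw}
\sum_{B(y,D+2\xi)}|\nabla\bar w|^2\le C\lambda|K| .
\end{equation}

Let $\Phi(y)=(\bar w)_{B(y,D)}$, so that $\nabla\Phi(y)=(\nabla\bar w)_K$. Tile $K$, up to a boundary layer, by cubes of side $n(\delta)$. Lemma \ref{dual} applies to the tiles that meet no $3O$. The rest of $K$ has relative volume at most $C_\delta(\rho r^d+1/D)=o(1)$. By \eqref{logenergy}, \eqref{barw} and Cauchy--Schwarz,
\[
|\nabla\Phi(y)|\le(1+\delta')\sqrt{\lambda/\ba}=(1+\delta')m .
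\]
By \eqref{barw} again, $\nabla\Phi$ varies on $B(y,\xi)$ by at most $Cm\sqrt{\xi/D}=C\delta m$. Following $[0,x]$ in steps of length about $\xi/2$, we obtain $\Phi(x)\ge\Phi(0)-(1+\delta')mN$.

There are no holes near $0$ or $x$. So \eqref{barw} shows that $\Phi$ and $\E w$ differ by at most $C_{\e,\delta}$ at these two points. Since $\E w(0)\ge-C$, Jensen's inequality gives
\[
\log(\E g(x)+\tau)\ge\E w(x)\ge-C_{\e,\delta}-(1+\delta')mN .
\]
Letting $\tau\to0$ proves the first inequality of Theorem \ref{T1}. \qed

\subsection{Proof of the lower bound on the mass}

Put $\beta=b/4$ and $R_0=\ell^{(d-1)(1+2\beta)}$. Consider nested grids of cubes with sides $R=2^kL$, $k\ge0$. There are two kinds of \emph{defects}.
\begin{itemize}
\item A small defect is a grid cube $Q\subset\Lambda$ of side $L$ with $Y_{r_0}(Q)<(1-\delta)\rho L^d$.
\item A large defect is a grid cube of side $R\ge R_0$ containing a cube of side $R^{(2-\beta)/d}$ that does not meet $A$.
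\end{itemize}
A site is \emph{regular} if it lies in no $3Q$ with $Q$ a large defect. A grid cube $Q\subset\Lambda$ of side $L$ is \emph{good} if it is not a defect and all sites of $3Q$ are regular.

\subsubsection*{Step 1: Decoupling the test function from the environment}

The next lemma prevents a function of low energy from concentrating on atypical fields. Norms without subscript are in $L^2(\mu_A)$.

\begin{lemma}\label{avg}
If $F$ depends only on the heights at regular sites and $v\in H^1(\mu_A)$ is bounded, then
\[
|\Cov(v^2,F)|\le C_\delta\,\ell^{1+2\beta}\Lip(F)\,\|v\|\,\|\partial v\| .
\]
\end{lemma}

\begin{proof}
By \eqref{HS}, the covariance is $2\E[v\sum_yu_F(y)\partial_yv]$. By \eqref{HSrep}, it suffices to show that
\[
\int_0^\infty\sup\|k_t(\cdot,y)\|_{\ell^2}\,dt\le C_\delta\ell^{1+2\beta},
\]
the supremum being over regular $y$ and all time-dependent conductances in $[c_-,c_+]$. Reversing time, $k_t(\cdot,y)$ is the value at time $t$ of a solution $q_s$ of the killed heat equation with $q_0=1_y$.

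Nash's inequality gives $\|q_t\|_{\ell^2}\le C(1+t)^{-d/4}$. The integral of this bound over $t\le CR_0^2$ is at most $C_\delta\ell^{1+2\beta}$, in every dimension.

For larger $t$, choose a grid size $R\ge R_0$ with $R^{2-\beta/2}\asymp t$. Differentiating the weighted norm gives $\|e^{|\cdot-y|/\sqrt t}q_s\|_{\ell^2}\le C$ for $s\le t$. Thus the sum of $q_s^2$ outside $B(y,R)$ is at most $C\exp(-cR^{\beta/4})$. Since $y$ is regular, $B(y,R)$ is covered with bounded overlap by cubes of volume $R^{2-\beta}$ that meet $A$. By \eqref{pinP},
\[
\frac d{ds}\|q_s\|_{\ell^2}^2\le-\frac c{R^{2-\beta}\log R}\Bigl(\|q_s\|_{\ell^2}^2-Ce^{-cR^{\beta/4}}\Bigr).
\]
Hence $\|q_t\|_{\ell^2}\le C_\delta t^{-2}$.
\end{proof}

\subsubsection*{Step 2: The mass term in a good cube}

\begin{lemma}\label{kill}
If $Q$ is good, and $u$ is bounded and vanishes on $A$, then
\[
\cE_Q(u)\ge(1-\delta')\lambda\sum_{y\in Q}\E u(y)^2 .
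\]
\end{lemma}

\begin{proof}
Let $z$ be $r_0$-isolated in $Q$, and put $\cE_z=\cE_{B(z,r_0)}(u)$. Among the annuli
\[
B(z,2^{-j}r_0)\setminus B(z,2^{-j-1}r_0),\qquad1\le j\le\lceil1/\delta\rceil,
\]
there is one, $S=S_z$, with $\cE_S(u)\le\delta\cE_z$. Let $B=B(z,r)$ be its outer cube. Let $\bar u$ be the conditional expectation of $(u)_S$ given the field outside $B$. The Poincar\'e inequalities in space and in the field give
\begin{equation}\label{ann}
\E\sum_S(u-\bar u)^2\le Cr^2\delta\,\cE_z .
\end{equation}

Let $\zeta$ be a cutoff with $\zeta(z)=1$ and $\zeta=0$ off $B$, whose gradient is at most $C/r$ and is supported on edges inside $S$. Given the field outside $B$, the function $\zeta(\bar u-u)$ takes the constant value $\bar u$ at $z$. So \eqref{cap} and \eqref{ann} give
\[
\E[c_B\bar u^2]\le\cE(\zeta(\bar u-u))\Big|_{\partial\text{ restricted to }B}\le(1+\delta')\cE_z .
\]
Take $\tilde c$ from Proposition \ref{one}. By \eqref{ann}, $\kappa\|(u)_S-\bar u\|^2\le C\delta\cE_z$, and so $\E[\tilde c\,(u)_S^2]\le(1+\delta')\cE_z$.

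On the other hand, $\|\partial(u)_S\|^2\le C_\delta r_0^{-d}\cE_z$, and Lemma \ref{avg} gives
\[
\E[\tilde c\,(u)_S^2]\ge(1-\delta')\kappa\|(u)_S\|^2-C_\delta\kappa\,\xi\,\ell^{-b/2}r_0^{-d/2}\|(u)_S\|\,\cE_z^{1/2}.
\]
The quantity $\kappa\xi^2r_0^{-d}=\ba(\ell/r_0)^d$ is a power of $\log\ell$, up to a constant. Hence the last term is $o(1)(\kappa\|(u)_S\|^2+\cE_z)$, and
\[
\kappa\|(u)_{S_z}\|^2\le(1+\delta')\cE_z .
\]

There are at least $(1-\delta)\rho L^d$ such points $z$, and their balls are disjoint. By Poincar\'e's inequality in $Q$ and \eqref{scales},
\[
\kappa\sum_z\|(u)_{S_z}-(u)_Q\|^2\le C_\delta\kappa r_0^{-d}L^2\cE_Q(u)=o(1)\cE_Q(u).
\]
Thus $\lambda L^d\|(u)_Q\|^2\le(1+\delta')\cE_Q(u)$. Finally, $\lambda\E\sum_Q(u-(u)_Q)^2\le C\lambda L^2\cE_Q(u)=o(1)\cE_Q(u)$.
\end{proof}

\subsubsection*{Step 3: The Agmon estimate}

The \emph{cost} of a path in $\mathbb R^d$ is the Euclidean length of its part at distance more than $3L$ from all grid cubes of side $L$ that are not good. Let $\mathsf d_A(y)$ be the infimal cost from $0$ to $y$.

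Fix $q\in(0,1)$. Let $\psi$ be $qm\,\mathsf d_A$, mollified at scale $L$ and normalized by $\psi(0)=0$. Then
\[
|\nabla\psi|\le(1+o(1))qm,\qquad|\nabla^2\psi|\le Cm/L,
\]
and both derivatives vanish outside the good cubes. Take $\Psi$ and $\gamma$ from Lemma \ref{primal}, and put $u=e^\Psi g$. Expanding $\cE(g,e^{2\Psi}g)=\cE(e^{-\Psi}u,e^\Psi u)$ and using \eqref{g},
\begin{align*}
\cE(u)={}&\E\,e^{2\Psi(0)}g(0)+\E\sum_yu(y)^2|\partial\Psi(y)|^2\\
&+\E\sum_{y,i}2V''(\nabla_i\phi(y))\bigl(\cosh\nabla_i\Psi(y)-1\bigr)u(y)u(y+e_i).
\end{align*}
We have $|\nabla\Psi|+|\Psi-\psi|\le C_\delta m$, and $u(y)u(y+e_i)\le(1+\delta)u(y)^2+C_\delta(\nabla_iu(y))^2$. Therefore
\begin{equation}\label{agmon}
(1-o(1))\cE(u)\le CG_A(0,0)+(1+\delta')\sum_y\E\bigl[u(y)^2\Gamma(\Psi)(y)\bigr].
\end{equation}
Only sites of good cubes contribute to the sum. Let $s=\ell^{1/2}$. By \eqref{pinP}, the sites within distance $s$ of $A$ contribute at most $C_\delta m^2s^d(\log s)\cE(u)=o(1)\cE(u)$.

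For any other $y$, let $\bar\gamma$ be the conditional expectation of $\gamma\circ\tau_y$ given the field outside $B(y,s)$. Subtracting from $u(y)^2$ the square of the conditional mean of $u(y)$, and using Poincar\'e's inequality in the field, we get
\[
\bigl|\E[u(y)^2(\gamma\circ\tau_y-\bar\gamma)]\bigr|\le C_\delta s\,\|u(y)\|\,\|\partial u(y)\| .
\]
By Lemma \ref{loc}, $\Lip\bar\gamma\le C_\delta s^{-\alpha}$ and $\E\bar\gamma=\mu(\gamma)+o(1)$. Both $s$ and $\ell^{1+2\beta}s^{-\alpha}$ are $o(\xi)$. So Lemma \ref{avg} gives
\[
\bigl|\E[u(y)^2(\gamma\circ\tau_y-\mu(\gamma))]\bigr|\le o(1)\bigl(\|u(y)\|^2+\xi^2\|\partial u(y)\|^2\bigr).
\]
By Lemmas \ref{primal} and \ref{kill}, the last term of \eqref{agmon} is now at most
\[
(1+\delta')q^2\ba m^2\sum_{Q\text{ good}}\sum_{y\in Q}\E u(y)^2+o(1)\cE(u)\le\bigl((1+\delta')q^2+o(1)\bigr)\cE(u).
\]
We can thus choose $q=1-\delta'$ so that $\cE(u)\le C_\delta G_A(0,0)$. Since $(\E u(x))^2\le CG_A(x,x)\cE(u)$, we conclude that
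\begin{equation}\label{quenched}
\mu_A(\phi_0\phi_x)\le C_\delta\sqrt{G_A(0,0)G_A(x,x)}\;e^{-(1-\delta')m\,\mathsf d_A(x)} .
\end{equation}

\subsubsection*{Step 4: Averaging over the pinned set}

Fix a large $M$. For small $\e$, a grid cube $Q$ of side $R$ is a defect with $\nu^Q$-probability at most $e^{-MR/L}$. For small defects this is point 3 of Theorem \ref{T4}. For large ones it follows from point 1 and a union bound, because $\e R^{2-\beta}/\sqrt{\log R}\ge R^{1+\beta/3}/L$ when $R\ge R_0$.

Whether $Q$ is a defect depends only on $A\cap Q$. Order disjoint grid cubes $Q_1,\dots,Q_n$ by their largest first coordinate. Each then lies outside $U(Q)$ for all later $Q$. So, if $R_i$ is the side of $Q_i$,
\begin{equation}\label{peierls}
\nu(Q_1,\dots,Q_n\text{ are defects})\le e^{-M\sum R_i/L}.
\end{equation}

There are finitely many defects, and the maximal ones are disjoint. Suppose that $\mathsf d_A(x)<(1-\delta)N$. Stop a path of cost less than $(1-\delta)N$ when it reaches Euclidean distance $N$ from the origin. Its free part is covered by the cubes $9Q$, with $Q$ a maximal defect.

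Following the path from each last visit to such a cube, we extract distinct maximal defects $Q_1,\dots,Q_n$. The gaps $g_0=\dist(0,9Q_1)$ and $g_i=\dist(9Q_i,9Q_{i+1})$ satisfy $\sum g_i\le N$. The cubes cover a displacement of at least $\delta N$, so $\sum R_i\ge c\delta N$. By \eqref{peierls}, the probability that such a sequence exists is at most
\[
e^{(1-cM\delta/2)N/L}\sum_{n\ge1}\ \sum_{Q_1,\dots,Q_n}\ \prod_{i=1}^ne^{-g_{i-1}/L-MR_i/(2L)} .
\]
Given $Q_i$ and $R_{i+1}$, the sum of $e^{-g_i/L}$ over $Q_{i+1}$ is at most $C(R_i/L)^d$. The series is therefore bounded by $\sum_{n\ge1}(C\sum_{k\ge0}2^{kd}e^{-M2^{k-1}})^n$. For $M=M(\delta)$ large we obtain
\[
\nu(\mathsf d_A(x)<(1-\delta)N)\le e^{-2N/L}\le e^{-2mN}.
\]
By Theorem \ref{T4}, $\nu[G_A(y,y)^2]\le C_\e$ for all $y$. Averaging \eqref{quenched} with Cauchy--Schwarz completes the proof of Theorem \ref{T1}. \qed

\section{The Gaussian case: Proof of Theorem \ref{T3}}\label{gauss}

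Here $G_A$ is the Green function of the $p$-walk killed on $A$, which is the covariance of $\mu_A$. We have $\nu(A\cup\{z\})=\e(2\pi G_A(z,z))^{-1/2}\nu(A)$.

For $d=2$, put $\mathsf g=1/(\pi\sqrt{\det\cQ})$ and $\ell=\e^{-1/2}|\log\e|^{1/4}$. We use the following facts from \cite[Appendix B]{BV}. The potential kernel is $\mathsf g\log|y|+O(1)$; $G_{B(0,R)^c}(0,0)=\mathsf g\log R+O(1)$; and $G_A(z,z)\le C\log(2+\dist(z,A))$.

\subsection{An exact equation}

For $x\notin A$ we have $(I-P)G_A(0,\cdot)(x)=1_{\{x=0\}}$, and
\[
G_{A\cup\{x\}}(0,\cdot)=G_A(0,\cdot)-\frac{G_A(0,x)}{G_A(x,x)}G_A(x,\cdot).
\]
Sum over the pairs $A$, $A\cup\{x\}$. The function $C_\Lambda(x)=\nu[G_A(0,x)]$ then satisfies, on $\Lambda$,
\begin{equation}\label{exact}
(I-P+\lambda(x))\,C_\Lambda(x)=1_{\{x=0\}},\qquad\lambda(x)=\frac\e{\sqrt{2\pi}}\,\tilde\nu\bigl[G_A(x,x)^{-3/2}\bigr],
\end{equation}
where $\tilde\nu(A)\propto\nu(A)G_A(0,x)$. If $C_\Lambda(x)=0$, we set $\lambda(x)=\lambda$. We claim that
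\begin{equation}\label{claim}
\lambda(x)\ge(1-\vartheta)\lambda\ \text{ on }\Lambda,\qquad\lambda(x)\le(1+\vartheta)\lambda\ \text{ if }B(x,1/\e)\subset\Lambda .
\end{equation}
The maximum principle, followed by $\Lambda\nearrow\Z^d$, then gives \eqref{sandwich}.

\subsection{Proof of \eqref{claim}}

Since $G_A(0,x)$ decreases in $A$ and $G_A(z,z)\ge1$ for $z\notin A$, each site of $\Lambda$ is pinned with $\tilde\nu$-probability at most $\e$. Take $r=\e^{-1/d}|\log\e|^{-2}$. Then
\[
\tilde\nu[G_A(x,x)^{-3/2}]\le G_{B(0,r)^c}(0,0)^{-3/2}+C|\log\e|^{-4},
\]
which proves the upper bound. For $d\ge3$, the lower bound follows from $G_A(x,x)\le\sigma^2$.

Let $d=2$. We extend point 1 of Theorem \ref{T4} to $\tilde\nu$. Fix $y$ and a large $R$, and let $A\in E_R=\{R<\dist(y,A)\le2R\}$. Fix three squares $S_j\subset B'=B(y,R/2)$ of side $R/100$ with disjoint triples. We show that
\begin{equation}\label{detour}
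G_A(0,x)\le R^C\sum_{j=1}^3G_{A\cup S_j}(0,x).
\end{equation}
Decompose the paths at their first and last visits to $B'$. As $G_A\le C\log R$ on $B'\times B'$, it suffices to find, for $z,z'\in B'$, an index $j$ with $G_{A\cup S_j}(z,z')\ge R^{-C}$.

Choose $j$ with $z,z'\notin3S_j$. Let $h$ be a $C/R$-Lipschitz cutoff, equal to $1$ on $B(y,3R/4)\setminus2S_j$ and vanishing on $S_j$ and off $B(y,R)$. Its Dirichlet energy for the conductances $p$ is bounded. Apply \eqref{picone} to $u=G_{A\cup S_j}(z,\cdot)+\tau$. It shows that $\log u$ has bounded energy on $\{h=1\}$. The effective resistance between $z$ and $z'$ in this set is at most $C\log R$, and $u(z)\ge1$. Hence $\log u(z')\ge-C\sqrt{\log R}$, and \eqref{detour} follows as $\tau\to0$.

For $S\subset S_j$, we have $G_{A\cup S}\ge G_{A\cup S_j}$ and $\nu(A\cup S)\ge(c\e/\sqrt{\log R})^{|S|}\nu(A)$. Summing over $S$ and using \eqref{detour},
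\[
\tilde\nu(E_R)\le3R^C\exp(-c\e R^2/\sqrt{\log R}).
\]
So $\tilde\nu(\dist(y,A)>\ell\log\ell)\le Ce^{-c\log^2\ell}$ for every $y$. The argument leading to \eqref{anchor} now gives $G_A(x,x)\le\sigma^2+C\log\log\ell$, with $\tilde\nu$-probability at least $1-C/\ell$. This proves \eqref{claim}.

\subsection{Proof of a) and b)}

We have $G^s=\sum_n(1+s)^{-n-1}p^{*n}$. Suppose that $p$ has an exponential moment. The local form of Cram\'er's theorem \cite[Appendix B]{BV} shows that, for small $s$, $G^s$ decays in direction $x$ at rate $\inf_{t>0}t(\log(1+s)+I(x/t))$. Here $I$ is the Cram\'er function, and $I(v)\sim\frac12v\cdot\cQ^{-1}v$ as $v\to0$. The rate is thus asymptotic to $(2s\,x\cdot\cQ^{-1}x)^{1/2}$ as $s\to0$, which gives a).

For $d=2$, we have $1-\hat p(k)=\frac12k\cdot\cQ k+O(|k|^{2+c})$. Fourier inversion gives
\[
G^s(0)=(2\pi\sqrt{\det\cQ})^{-1}\log(1/s)+\mathrm{const}+o(1),
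\]
and b) follows. \qed

\appendix
\section{Some properties of gradient fields}\label{appA}

We assume (C) and recall the results that are used without proof.

\emph{Brascamp--Lieb inequality} \cite{BL,DGI}. Under $\mu_A^\eta$, $\Var F\le c_-^{-1}\E\langle\partial F,G_A\partial F\rangle$. Centered linear functionals are sub-Gaussian, with this bound as variance parameter. In particular, $\Var F\le Cr^2\E|\partial F|^2$ if $A^c$ lies in a cube of side $r$.

\emph{Lattice Poincar\'e inequalities.} On a cube or a dyadic cubic annulus of size $r$, the Poincar\'e constant is at most $Cr^2$. The effective resistance between two points of a cube $Q$ of side $l\ge2$ is at most $C\log l$. Hence
\begin{equation}\label{pinP}
\sum_Qv^2\le Cl^d\log l\sum_Q|\nabla v|^2\qquad\text{if $v$ vanishes somewhere in }Q.
\end{equation}

\emph{Helffer--Sj\"ostrand representation} \cite{NS,DGI,GOS}. For Lipschitz $F$ there is $u_F$, vanishing on $A$, such that
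\begin{equation}\label{HS}
\cE(u_F,v)=\E\sum_{y\notin A}v(y)\,\partial_yF,\qquad\Cov(F,J)=\E\sum_{y\notin A}u_F(y)\,\partial_yJ,
\end{equation}
for all $v$ vanishing on $A$ and all $J\in H^1$. It is given by
\begin{equation}\label{HSrep}
u_F(x,\phi)=\mathbb E_\phi\int_0^\infty\sum_yk_t(x,y)\,\partial_yF(\phi_t)\,dt .
\end{equation}
Here $\phi_t$ is the Langevin dynamics started at $\phi$, and $k_t$ is the kernel of the walk with jump rates $V''(\nabla\phi_t)$, killed on $A$. In \eqref{g}, $g=u_{\phi_0}$.

\emph{De Giorgi--Nash estimate} (\cite[Appendix B]{GOS}, \cite[Proposition 2.4]{AD}). There is $\alpha\in(0,1)$ with the following property. If $\partial_tw+\nabla^*a\nabla w=0$ on $[-s^2,0]\times B(x,s)$, with time-dependent conductances $a\in[c_-,c_+]$, then
\begin{equation}\label{nash}
|\nabla w(0,\cdot)|\le Cs^{-\alpha}\sup|w|\qquad\text{on }B(x,s/2).
\end{equation}

\emph{Coupling} \cite{FS}. Run the dynamics for $\mu_A^\eta$ and $\mu_A^{\eta'}$ with the same noise. Their difference solves such a parabolic equation. By the maximum principle, in the stationary coupling it is bounded everywhere by $\|\eta-\eta'\|_\infty$.

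\begin{lemma}\label{loc}
There is an ergodic gradient Gibbs measure $\mu$, invariant under the lattice symmetries, with the following property. If $\gamma$ is a local Lipschitz function of the gradients and $A\cap B(x,s)=\emptyset$, $s\ge2$, then $\eta\mapsto\mu_A^\eta(\gamma\circ\tau_x)$ is $C_\gamma s^{-\alpha}$-Lipschitz, and
\[
|\mu_A^\eta(\gamma\circ\tau_x)-\mu(\gamma)|\le C_\gamma s^{-\alpha}(\log s+\|\eta\|_\infty).
\]
If $d\ge3$, then $f_{A,z}$ and its first two derivatives converge pointwise to those of a density $f$, as $\dist(z,A)\to\infty$.
\end{lemma}

\begin{proof}
The Lipschitz bound follows from the coupling and \eqref{nash}. Now let $A$ and $A'$ both avoid $B(x,s)$, and condition $\mu_A$ and $\mu_{A'}$ on the field outside this ball. Adding a constant to the boundary values does not affect the gradients. The mean oscillation of these values is at most $C\log s$, by Brascamp--Lieb. Hence
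\[
|\mu_A(\gamma\circ\tau_x)-\mu_{A'}(\gamma\circ\tau_x)|\le C_\gamma s^{-\alpha}\log s .
\]
This defines $\mu$ and proves its invariance and the estimate. It also shows that the conditional expectation of $\gamma$, given the field outside $B(0,s)$, tends to $\mu(\gamma)$ in $L^1(\mu)$. So $\mu$ is mixing.

If $d\ge3$, then $\mu_A[(\phi)_{B(z,s)}^2]\le Cs^{2-d}$ for all $A$, so the heights converge in law as well. Finally, $f_{A,z}(t)$ is the mean of the conditional density of $\phi_z$ at $t$, given its neighbors. By the bounds on $V''$, this conditional density and its first two $t$-derivatives are bounded continuous functions of the neighboring heights.
\end{proof}

\section{On the effective stiffness}

We need two local forms of the homogenization of \cite{NS,GOS}. Quantitative results of this kind, for H\"older continuous $V''$, are in \cite{AW}. We prove the versions used above.

\begin{lemma}\label{primal}
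For $\delta>0$ there are $F\in\mathcal S^d$ and a bounded, Lipschitz, local, symmetric-matrix-valued function $\gamma$ of the gradients, with $\mu(\gamma)\le(\ba+\delta)I$, such that the following holds. For any deterministic $\psi$, the function $\Psi(x)=\psi(x)+\nabla\psi(x)\cdot F(\tau_x\phi)$ satisfies
\[
\Gamma(\Psi)(x)\le\nabla\psi(x)\cdot\gamma(\tau_x\phi)\nabla\psi(x)+C_\delta|\nabla^2\psi(x)|^2 .
\]
\end{lemma}

\begin{proof}
The infimum \eqref{abar} is the squared distance to a linear subspace of a Hilbert space. So near-minimizers can be taken linear in $\theta$, of the form $\theta\cdot F$. With $\theta=\nabla\psi$,
\[
\nabla_i\Psi(x)=\theta_i(x)+\theta(x)\cdot(D_iF)(\tau_x\phi)+\nabla_i\theta(x)\cdot F(\tau_{x+e_i}\phi).
\]
Separate the last term by Young's inequality. Then replace $V''$ by a bounded Lipschitz majorant that is close to it in $L^1(\mu)$.
\end{proof}

\begin{lemma}\label{dual}
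For $\delta>0$ there is $n=n(\delta)$ with the following property. If $Q$ is a cube of side $n$, $\dist(Q,A)>s\ge n$ and $\|\eta\|_\infty\le s^{\alpha/2}$, then for all $v$, under $\mu_A^\eta$,
\[
\cE_Q(v)\ge(\ba-\delta)\,|Q|\,|(\E\nabla v)_Q|^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Enlarging the class in \eqref{abar}.} Let $\mathcal W$ be the Hilbert space of $F\in L^2(\mu)$ with weak derivatives satisfying $\sum_y\mu[(\partial_yF)^2]<\infty$. We claim that $\mathcal S$ is dense in $\mathcal W$.

Suppose that $F\perp\mathcal S$ in $\mathcal W$. Given $J\in\mathcal S$ and a cube $B$, let $J_B=\int_0^\infty e^{-t}P_t^BJ\,dt$, where $P^B_t$ is the Langevin semigroup in $B$ with frozen exterior. This is a bounded local function of the gradients, and the maximum principle gives $\Lip J_B\le\Lip J$. By mollification, $J_B$ lies in the closure of $\mathcal S$. The resolvent equation and orthogonality give
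\[
\mu(FJ)=\mu(FJ_B)+\sum_{y\in B}\mu(\partial_yF\,\partial_yJ_B)=-\sum_{y\notin B}\mu(\partial_yF\,\partial_yJ_B).
\]
The right side is at most $\Lip(J)(\sum_{y\notin B}\mu[(\partial_yF)^2])^{1/2}$ in absolute value, and this vanishes as $B\nearrow\Z^d$. So $F=0$. Hence the infimum in \eqref{abar} may be taken over $\mathcal W$.

\emph{Step 2: A stationary limit.} Suppose that the statement fails for every $n$. We obtain measures, cubes $Q_n$ and functions $v_n$ such that, along a subsequence,
\[
(\E\nabla v_n)_{Q_n}\to\theta,\qquad|\theta|=1,\qquad\cE_{Q_n}(v_n)\le(\ba-\delta)|Q_n| .
\]
For bounded continuous local functions $J$ of the gradients, consider the averages over $x\in Q_n$ of
\[
\E[\nabla_iv_n(x)\,J(\tau_x\phi)]\qquad\text{and}\qquad\E[\partial_{x+y}v_n(x)\,J(\tau_x\phi)] .
\]
By Lemma \ref{loc} and Cauchy--Schwarz, along a further subsequence they converge to $\mu(\omega_iJ)$ and $\mu(\omega'_yJ)$, for some $\omega_i,\omega'_y\in L^2(\mu)$. We have $\mu(\omega_i)=\theta_i$. Writing the energy as a supremum over test functions, we also get
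\begin{equation}\label{lsc}
\mu\Bigl[\sum_iV''(\nabla_i\phi(0))\,\omega_i^2+\sum_y\omega_y'^2\Bigr]\le\ba-\delta .
\end{equation}
The operators $\nabla_i$, $\nabla_j$ and $\partial_y$ commute on $v_n$. Shifting the averaging cube by one site produces an error $O(n^{-1/2})$. With $T_xJ=J\circ\tau_x$, the limits therefore satisfy
\[
D_j\omega_i=D_i\omega_j,\qquad\partial_y\omega_i=T_{e_i}\omega'_{y-e_i}-\omega'_y .
\]
The second identity holds weakly. To obtain it, integrate by parts in $\phi_{x+y}$ against smooth $J$ with compact support in the gradients adjacent to $y$.

\emph{Step 3: Approximate potentials.} By the first identity, we can define $v(x)\in L^2(\mu)$ by $v(0)=0$ and $\nabla_iv(x)=T_x\omega_i$. By the second, $\partial_yv(x)=T_x\omega'_{y-x}-\omega'_y$. Thus $F_k=-(v)_{B(0,k)}$ belongs to $\mathcal W$, and
\[
D_iF_k=\omega_i-\frac1{|B(0,k)|}\sum_{x\in B(0,k)}T_x\omega_i,\qquad
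\partial_yF_k=\omega'_y-\frac1{|B(0,k)|}\sum_{x\in B(0,k)}T_x\omega'_{y-x}.
\]
The first average tends to $\theta_i$ in $L^2(\mu)$, by ergodicity. The second tends to $0$ in $\ell^2(\Z^d;L^2(\mu))$. Indeed, this is clear for families $\omega'$ with finite support in $y$, and the averaging operator is a contraction. So the functional in \eqref{abar}, evaluated at $F_k$, converges to the left side of \eqref{lsc}. This contradicts Step 1.
\end{proof}

\end{document}
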